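\documentclass[oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ot}{\otimes}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Kn}{\mathrm{K}(n)}
\newcommand{\KK}{\mathrm{K}_0}
\newcommand{\V}{\mathrm{V}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\Eq}{\mathrm{Eq}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\num}{\mathrm{num}}
\DeclareMathOperator{\ev}{ev}
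\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rk}[Def]{Remark}
\newtheorem{Exl}[Def]{Example}
\theoremstyle{plain}
\newtheorem{Th}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cr}[Def]{Corollary}
\newtheorem{Lm}[Def]{Lemma}
\newtheorem*{Th-intro}{Theorem}
\newtheorem*{Cr-intro}{Corollary}

\begin{document}

\title[Residues of Morava motives and rational points]
{Residues of Morava motives\\ and a trace formula for rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rational points of a variety over a finite field are counted by a trace on its cohomology.
The same holds over $\CC((t))$, if points are counted by the Euler characteristic of the motivic Serre invariant.
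Over $\CC((t_1))((t_2))$ neither cohomology nor the rational motive determines this count.
We show that the missing information is contained in Morava K-theories, one height being used for each new variable.

For every smooth projective variety over $\CC((t_1))\ldots((t_{n+1}))$,
the count of points over the maximal prime-to-$p$ extension
is the value of a character of the Grothendieck ring of $\Kn$-motives.
In particular, over any iterated Laurent series field it depends only on the Chow motive modulo $p$.

We also construct a residue homomorphism from the Grothendieck ring of $\Kn$-motives over $k((t))$
to that of numerical $\mathrm{K}(n-1)$-motives over $k$.
On varieties it is the motivic Serre invariant,
and on the invertible motives of Lavrenov and Sechin it is the tame symbol of Milnor K-theory.
It shows that twisted forms of a sum of Tate motives can have continuous moduli.
\end{abstract}

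\maketitle

\section*{Introduction}

\subsection*{Counting points by means of motives}

By the Grothendieck--Lefschetz formula, the number of points of a smooth projective variety over a finite field
depends only on its motive with rational coefficients.
Over a complete discretely valued field there are usually infinitely many points, but they can still be counted.
Following Serre \cite{Ser}, Loeser and Sebag \cite{LoS} attach to a smooth projective variety $X$ over $F((t))$
the class $S(X)$ of the special fibre of a weak N\'eron model.
It lies in the Grothendieck ring of $F$-varieties modulo the relation $[\Aff^1]=1$.
Nicaise and Sebag \cite{NS} proved that for $F=\CC$ the Euler characteristic of $S(X)$
is the trace of the monodromy on the cohomology of $X$.
So the rational motive again determines the count.

The invariant $S$ extends to all varieties \cite{Ni}, and can therefore be iterated.
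This gives a way to count points over the fields
$$K_r=k((t_1))\ldots((t_r)).$$
For $r\ge 2$ the link with cohomology breaks.
The conic $x^2=t_1y^2+t_2z^2$ has no points, although its rational motive is that of $\PP^1$.
Here the difference is seen by algebraic K-theory, through the quaternion algebra $(t_1,t_2)$.
For the Pfister quadric of the symbol $\{t_1,t_2,t_3\}$ even the K-theoretic motive is that of a split quadric.

\subsection*{Morava motives}

Fix a prime $p$. The algebraic Morava K-theories $\Kn$ lie between K-theory and Chow groups modulo $p$.
Sechin \cite{Se} constructed Chern classes and a gamma filtration on them,
and showed that $\Kn$ recovers the Chow groups up to codimension $p^n$.
He also proposed to study motives by going up through the heights one at a time.
The guiding principle of Sechin and Semenov \cite{SS} says what should appear at height $n$
for a projective homogeneous variety: its cohomological invariants of degree $n+1$.
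For $p=2$, Lavrenov and Sechin \cite{LS} attached an invertible $\Kn$-motive $L_\alpha$
to every $\alpha\in\mathrm{K}^M_{n+1}/2$, with a view to categorifying Milnor K-theory.

These results concern varieties whose motives become Tate over an algebraic closure.
We ask what arithmetic information is carried by the $\Kn$-motive of an \emph{arbitrary} smooth projective variety.
Our answer is that it plays, over a local field of dimension $n+1$,
the role that the rational motive plays over a finite field.

\subsection*{Results of the paper}

Let $k$ be a field of characteristic $0$ containing all roots of unity, and let $n\ge1$.
We denote by $\Mot_n(F)$ the category of $\Kn$-motives over a field $F$, with Tate twists identified.
Since these motives are $p$-local, we count points after adjoining to the field the roots of $t$ of order prime to $p$.
The resulting version of the Serre invariant is denoted by $S_p$, and its $r$-fold iterate by $S_p^r$.

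\subsubsection*{The trace formula}

Assume that $k$ is algebraically closed. For a variety $X$ over $K_r$ put
$$N_p(X)=\chi\bigl(S^r_p(X)\bigr)\in\ZZ .$$
This invariant is additive and multiplicative.
If $X$ is finite, it is the number of points of $X$ over the maximal prime-to-$p$ extension of $K_r$.

\begin{Th-intro}[Theorem \ref{th:trace}]
There exists a ring homomorphism
$$\theta\colon \KK\bigl(\Mot_n(K_{n+1})\bigr)\longrightarrow \ZZ[\mu_{p^\infty}]$$
such that $N_p(X)=\theta[M(X)]$ for every smooth projective variety $X$ over $K_{n+1}$.
\end{Th-intro}

Nothing is assumed about the geometry or the reduction of $X$.
For $p=2$ the character $\theta$ takes the value $-1$ on $L_{\{t_1,\ldots,t_{n+1}\}}$,
and the theorem becomes false if one more variable is added.

\begin{Cr-intro}[Corollary \ref{cr:chow}]
For every $r$, the number $N_p(X)$ of a smooth projective variety over $K_r$
depends only on its Chow motive with $\FF_p$-coefficients.
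For $r\le 2$ it depends only on the derived category of $X$.
\end{Cr-intro}

\subsubsection*{Residues}

With fewer variables the motive determines more than a number.
Let $\Num_h(k)$ be the category of numerical $\mathrm{K}(h)$-motives over $k$
with coefficients in a large algebraically closed field (Section \ref{sec:num}).
For $h=0$ these are Grothendieck's numerical motives with coefficients in $\CC_p$, with Tate twists identified.

\begin{Th-intro}[Theorem \ref{th:residue}]
For $1\le r\le n$ there exists a ring homomorphism
$$\partial\colon \KK\bigl(\Mot_n(K_r)\bigr)\longrightarrow \KK\bigl(\Num_{n-r}(k)\bigr)$$
with the following properties.
\begin{enumerate}[i)]
\item For every smooth projective $X$, the element $\partial[M(X)]$ is the class of the motive of $S_p^r(X)$.
\item If $p=2$ and $r=1$, then $\partial[L_\alpha]=[L_{\partial\alpha}]$ for all $\alpha\in \mathrm{K}^M_{n+1}(k((t)))/2$,
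where $\partial\alpha\in \mathrm{K}^M_n(k)/2$ is the tame symbol.
\end{enumerate}
\end{Th-intro}

Thus the Serre invariant and the tame symbol are restrictions of a single map.
It also detects information that Galois cohomology does not see.

\begin{Cr-intro}[Corollary \ref{cr:moduli}]
The Chow motive modulo $2$ of the conic bundle $a^2-tb^2=f(z)$ over $\CC((t))$
determines the Jacobian of the curve $y^2=f(z)$ up to isogeny.
In particular, a sum of Tate motives can have uncountably many forms that are split by one quadratic extension.
\end{Cr-intro}

The results have three limitations.
The residue is a map of Grothendieck rings, not a functor.
We work only in residue characteristic $0$.
For odd $p$ the two homomorphisms are constructed in full,
but we do not compare them with Milnor K-theory, nor do we prove that the number of variables is optimal.

\subsubsection*{Methods and ideas of the proof}

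The character $\theta$ is modelled on the Brauer character of a projective module:
one lifts an idempotent to characteristic $0$ and then takes a trace.
There are three steps.

The first step concerns generic twists of varieties with an action of $\mu_N^r$.
A summand of the $\Kn$-motive of such a twist lifts, uniquely up to isomorphism,
to an equivariant motive whose coefficients are a deformation of the formal group law.
The reason is a nilpotence lemma that goes back to Rost and to Vishik and Zainoulline \cite{VZ}.

In the second step we evaluate the equivariant parameters at torsion points of the deformed group,
and so pass to the fixed locus.
This is the idea of the character theory of Hopkins, Kuhn and Ravenel \cite{HKR} and of its transchromatic version \cite{St}.
The drop in height is the one found by Greenlees and Sadofsky \cite{GS}.
A formal group of height $n$ accounts for $n$ variables.
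The last variable is absorbed by the trace of a monodromy operator, much as in the $2$-characters of \cite{GK}.
Related arguments with Euler characteristics and fixed points appear in \cite{ELW,Ha}.

The third step deals with arbitrary varieties.
We substitute $t_i=s_iu_i$ and apply Ayoub's nearby cycle functor with respect to all the $u_i$.
As in Verdier's specialization, the new variables $s_i$ keep track of the monodromy.
The result is a mixed motive over $k(s_1,\ldots,s_r)$.
We show that its weight complex consists of generic twists,
and that the alternating sum of their fixed loci is the iterated Serre invariant.
In one variable, the class of the nearby cycles in the Grothendieck group of all motives was computed in \cite{AIS}.
We need it in the Grothendieck group of generic twists, where our characters are defined.

\subsubsection*{Outline of the paper}

Section \ref{sec:prelim} collects the definitions and the results that we quote.
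Sections \ref{sec:lift}, \ref{sec:fix} and \ref{sec:spec} carry out the three steps.
Section \ref{sec:main} contains the proofs of the main theorems, the corollaries, and examples showing that the hypotheses are needed.

\section{Preliminaries}\label{sec:prelim}

The field $k$, the prime $p$ and the height $n$ are as above, and all base fields contain $k$.
Varieties are reduced and quasi-projective, but need not be connected or equidimensional.
An action of a profinite group is assumed to factor through a finite quotient.
For an additive category, $\KK$ denotes the Grothendieck group with respect to direct sums.
We put
$$\V(F)=\KK(\mathrm{Var}_F)/([\Aff^1]-1).$$

\subsection{Free theories and their motives}

Let $\LL$ be the Lazard ring and let $R$ be a ring with a formal group law.
We write $R^*(X)=\Omega^*(X)\ot_\LL R$, where $\Omega^*$ is algebraic cobordism \cite{LM}, and we forget the grading.
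We use the standard properties of these theories:
pull-backs, projective push-forwards, homotopy invariance, the projective bundle formula,
the excess intersection formula and the localization sequence.
The value on the generic fibre of a morphism is the colimit of the values over dense open subsets of the base.

The tensor category $\Mot_R(F)$ is the idempotent completion of the category of smooth projective $F$-varieties
with $\Hom(X,Y)=R^*(X\times Y)$. We write $M(X)$ for the motive of $X$.
The usual graded category of motives maps to $\Mot_R(F)$, all Tate objects going to the unit $\un$.
Our results therefore apply to graded motives as well.
By the Riemann--Roch theorem, an isomorphism of formal group laws over $R$
gives a tensor equivalence that preserves the motives of varieties.
The blow-up formula \cite{NZ} and Bittner's theorem \cite{Bi} show that $X\mapsto[M(X)]$
extends to a ring homomorphism $\V(F)\to\KK(\Mot_R(F))$.

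Fix a $p$-typical formal group law of height $n$ over $\FF_p$.
We denote by $\Kn^*$ the corresponding theory with coefficients $\overline{\FF}_p$, and by $\Mot_n(F)$ its motives.
Motives with coefficients $\FF_p$ or $\ZZ_{(p)}$ map to this category.

\subsection{Numerical motives and a deformation of the formal group}\label{sec:num}

For $Z$ smooth projective, let $R^*_\num(Z)$ be the quotient of $R^*(Z)$
by the kernel of the pairing $(x,y)\mapsto\deg(xy)\in R$.
Products, pull-backs and push-forwards descend to these quotients.

\begin{Lm}\label{lm:finite}
If $R$ is a valuation ring or a field, then $R^*_\num(Z)$ is a free $R$-module of finite rank.
\end{Lm}
\begin{proof}
The module is torsion-free, so it is enough to show that it is finitely generated.
Characteristic classes give a graded ring homomorphism $\Omega^*(Z)\to\CH^*_\num(Z)[b_1,b_2,\ldots]$.
Its kernel is numerically trivial, because $\LL$ embeds into $\ZZ[b_1,b_2,\ldots]$.
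Each graded piece of the target is a finitely generated group,
and $\Omega^*(Z)$ is generated over $\LL$ in degrees $0,\ldots,\dim Z$ \cite[Section 4.4]{LM}.
\end{proof}

Let $C_0=\CC_p$ and $\pi=p$.
For $h>0$ let $C_h$ be the completion of an algebraic closure of $\FF_p((\pi))$.
By Lazard's theorem there is, up to isomorphism, one formal group law of height $h$ over $C_h$;
for $h=0$ it is the additive law.
We denote by $\Num_h(k)$ the corresponding category of numerical motives.
Its Hom spaces are finite-dimensional, so the Krull--Schmidt theorem holds
and $\KK(\Num_h(k))$ is a free abelian group.

\begin{Lm}\label{lm:formal}
Let $1\le m\le n$ and $h=n-m$. Let $\OO$ be the ring of integers of $C_h$ and $\mathfrak m$ its maximal ideal.
The formal group law of $\Kn^*$ lifts to a law $\mc G$ over $\OO$ that has height $h$ over $C_h$,
and there is an injective homomorphism
$$\phi\colon(\QQ_p/\ZZ_p)^m\to\mc G(\mathfrak m).$$
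\end{Lm}
\begin{proof}
The given law is determined by the images of the Araki generators $v_i$ in $\FF_p$.
If $h=0$, lift these images to $\ZZ_p$.
If $h>0$, send $v_h$ to $\pi$ and keep the other images.
In both cases $[p](x)=g(x^{p^h})$, where $g$ is a homomorphism of formal group laws
with $g'(0)\ne0$ and Weierstrass degree $p^m$.
The derivative of $g$ is $g'(0)$ times a unit of $\OO[[x]]$, so the roots of $g$ are simple.
By Weierstrass preparation, $[p]$ is surjective on $\mc G(\mathfrak m)$ and its kernel has order $p^m$.
Hence the $p$-primary torsion of $\mc G(\mathfrak m)$ is isomorphic to $(\QQ_p/\ZZ_p)^m$.
\end{proof}

\subsection{The motivic Serre invariant}\label{sec:serre}

A weak N\'eron model of a smooth projective variety $X$ over $F((t))$
is a smooth separated $F[[t]]$-model $\mc U$ of finite type
to which every point of $X$ over an unramified extension extends.
We denote its special fibre by $\mc U_0$.
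The smooth locus of a regular projective model is an example.

\begin{Th}[{\cite{LoS}, \cite[Th.~5.4]{Ni}}]
There is a unique ring homomorphism $S\colon\V(F((t)))\to\V(F)$
such that $S(X)=[\mc U_0]$ whenever $\mc U$ is a weak N\'eron model of a smooth projective variety $X$.
\end{Th}

Suppose that $X$ has a regular projective model whose special fibre $\sum m_iE_i$ has strict normal crossings. Then
$$S\bigl(X\ot F((t^{1/d}))\bigr)=\sum_{m_i\mid d}[\widetilde E_i^\circ],$$
where $\widetilde E_i^\circ$ is an \'etale cover of an open part of $E_i$ that does not depend on $d$ \cite[Section 4]{NS}.
So the left-hand side has the same value for all sufficiently divisible $d$ prime to $p$.

\begin{Def}
We denote this value by $S_p(X)$.
It defines a ring homomorphism $S_p\colon\V(F((t)))\to\V(F)$,
and by iteration a ring homomorphism $S_p^r\colon\V(K_r)\to\V(k)$.
\end{Def}

The following way to compute $S$ comes from Edixhoven \cite{Ed}.

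\begin{Lm}\label{lm:edixhoven}
Let $X$ be smooth projective over $F((t))$ and let $\tau^e=t$.
Let $\mc U$ be a quasi-projective weak N\'eron model of $X\ot F((\tau))$
to which the Galois action of $\mu_e$ extends.
Then $S(X)=[\mc U_0^{\mu_e}]$.
\end{Lm}
\begin{proof}
Let $\mc W$ be the fixed locus of $\mu_e$ in the Weil restriction of $\mc U$ from $F[[\tau]]$ to $F[[t]]$.
It is smooth over $F[[t]]$ and has generic fibre $X$.
An unramified point of $X$ extends to an equivariant section of $\mc U$, so $\mc W$ is a weak N\'eron model.

The special fibre $\mc W_0$ parametrizes equivariant sections of $\mc U$ modulo $\tau^e$.
Equivariant sections modulo $\tau$ form $\mc U_0^{\mu_e}$.
For $i\geq 1$, the equivariant lifts of a section from $\tau^i$ to $\tau^{i+1}$
form a torsor under a weight space of the tangent bundle,
because $\mc U$ is smooth and $e$ is invertible.
So $\mc W_0\to\mc U_0^{\mu_e}$ is a tower of affine bundles.
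\end{proof}

\begin{Exl}\label{ex:twist}
Let $Y$ be a smooth projective $F$-variety with an involution,
and let $X$ be its twist by $F((\sqrt t))/F((t))$.
The lemma applies to the constant model, also after adjoining a root of $t$ of odd order.
It gives $S_2(X)=[Y^{\mu_2}]$.

Write $Q_\beta$ for the Pfister quadric of a symbol $\beta$ over $F$, and let $q$ be its quadratic form.
Then $Q_{\{t\}\beta}$ is the twist of the quadric $q(x)=q(y)$ by the involution $y\mapsto-y$.
Therefore $S_2(Q_{\{t\}\beta})=2[Q_\beta]$. In degree one we get $S_2(Q_{\{t\}})=0$.
\end{Exl}

\subsection{Nearby cycles}\label{sec:nearby}

We use the six operations in the stable motivic category $\SH$ \cite{Ay1}.
For a variety $a\colon Z\to\Spec F$ put $h(Z)=a_!\un\in\SH(F)$.
The next theorem collects the properties of the nearby cycle functor that we need;
see \cite[Section 3.5, Th.~3.3.44]{Ay1}, \cite[Scholie 1.3.26]{Ay2} and \cite{AIS}.

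\begin{Th}[Ayoub]\label{th:ayoub}
There is a triangulated tensor functor $\Psi\colon\SH(F((u)))\to\SH(F)$ with the following properties.
\begin{enumerate}[i)]
\item Its composition with the base change from $F$ to $F((u))$ is isomorphic to the identity as a tensor functor.
\item The object $\Psi(A)$ does not change when $A$ is pulled back to $F((u^{1/N}))$.
\item Let $\mc X$ be a regular flat projective $F[[u]]$-scheme with generic fibre $X$.
Assume that the special fibre $a\colon D\to\Spec F$ is a reduced strict normal crossings divisor $\sum D_i$ with $D_i$ smooth.
Then $\Psi(h(X))\cong a_!A$ for an object $A\in\SH(D)$ such that $A|_{D_i}\cong v_{i*}\un$,
where $v_i$ is the inclusion of $D_i\setminus\bigcup_{l\ne i}D_l$ into $D_i$.
\end{enumerate}
\end{Th}

We also recall a consequence of localization and purity.
Let $v$ be the inclusion of the complement of a strict normal crossings divisor $\sum E_l$ in a smooth variety.
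For a set of indices $J$, possibly empty,
let $i_J$ be the inclusion of $\bigcap_{l\in J}E_l$ and let $N_J$ be its normal bundle. Then
\begin{equation}\label{eq:purity}
v_*\un\ \text{ is an iterated extension of the objects }\ i_{J*}\Sigma^{-N_J}\un\,[\,|J|\,],\ \text{ each taken once.}
\end{equation}

\subsection{Weight complexes}\label{sec:weights}

For a smooth variety $X$ one has $\MGL^{2i,i}(X)=\Omega^i(X)$ and $\MGL^{a,b}(X)=0$ for $a>2b$ \cite{Le,Ho}.
By duality, the $\MGL$-modules $h(X)(i)[2i]\wedge\MGL$ with $X$ smooth projective
form the category of graded cobordism correspondences,
and there are no morphisms of positive degree between them.

Take any family of smooth projective varieties that contains the point and is closed under products.
Let $\mc T$ be the thick subcategory of $\MGL$-modules generated by the corresponding objects $h(X)(i)[2i]\wedge\MGL$,
and let $\mc H$ consist of the summands of their finite sums.
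Then $\mc T$ has a bounded weight structure with heart $\mc H$ \cite[Section 4.3]{Bo}.
The weight complex functor
$$\mc T\to K^b(\mc H)$$
is a triangulated tensor functor that is the identity on $\mc H$ \cite{So}, \cite[Cor.~4.5]{Ao}.
For an idempotent complete additive category $\mc A$, the category $K^b(\mc A)$ is idempotent complete,
and the Euler characteristic identifies its Grothendieck group with $\KK(\mc A)$ \cite[Section 5]{Bo}.

Finally, let $\mc K(F)$ be the full subcategory of free modules $A\wedge\MGL$ with $A\in\SH(F)$.
Its morphisms are the maps $A\to A'\wedge\MGL$ in $\SH(F)$.
By Theorem \ref{th:ayoub}~i), the functor $\Psi$ preserves the commutative monoid $\MGL$.
It therefore induces an additive tensor functor
\begin{equation}\label{eq:kleisli}
\mc K(F((u)))\to\mc K(F),\qquad A\wedge\MGL\mapsto\Psi(A)\wedge\MGL,
\end{equation}
which fixes the Tate objects and the elements of $\LL$.

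\section{Lifting motives of generic twists}\label{sec:lift}

Fix $r\ge1$. Put $G=\hat\mu^{\,r}$, where $\hat\mu=\varprojlim\mu_N$,
and let $\Pi=\ZZ_p(1)^r$ be its pro-$p$ Sylow subgroup.
Let $L=k(s_1,\ldots,s_r)$.

\begin{Def}
Let $Y$ be a $k$-variety on which $G$ acts through $\mu_N^r$.
Its \emph{generic twist} $Y^\xi$ is the generic fibre of
$$(Y\times\Gm^r)/\mu_N^r\longrightarrow\Gm^r/\mu_N^r=\Spec k[s_1^{\pm1},\ldots,s_r^{\pm1}].$$
It is an $L$-variety that does not depend on $N$.
We denote by $\Tw$ the full subcategory of $\Mot_n(L)$
formed by the summands of the motives $M(Y^\xi)$ with $Y$ smooth projective.
\end{Def}

The category $\Tw$ is closed under sums and tensor products.
We show that its objects remember the group action.

\subsection{Nilpotence}

The following lemma is a form of Rost nilpotence; see \cite{VZ} and \cite[Appendix A]{LS}.

\begin{Lm}\label{lm:nilp}
Let $B$ be a smooth connected variety, let $X\to B$ be smooth projective,
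and let $R$ be a ring with a formal group law.
If $g\in R^*(X\times_BX)$ vanishes over a dense open subset of $B$,
then $g$ is nilpotent for the composition of relative correspondences.
\end{Lm}
\begin{proof}
We first show that $g$ vanishes over a smooth dense open subset of every integral subvariety $V\subset B$.
We use induction on the codimension.
Near its generic point, $V$ is a smooth principal divisor in a smooth integral subvariety $V'$.
After shrinking $V'$, the restriction of $g$ to the family over $V'$ vanishes outside $V$.
So it is a push-forward from the family over $V$.
Its restriction to that family is zero, since the normal bundle is trivial.

Let $I_e$ be the group of classes supported over a closed subset of $B$ of dimension at most $e$.
It is generated over $R$ by classes $f=[W\to X\times_BX]$,
where $W$ is smooth and connected and its image in $B$ has closure $V$ of dimension at most $e$.
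The composition $g\circ f$ is a push-forward of the pull-back of $g$ to $W\times_BX$.
This pull-back vanishes over a dense open subset of $V$, so $g\circ f\in I_{e-1}$.
Hence $g^{\dim B+1}=0$.
\end{proof}

\subsection{Equivariant motives}\label{sec:eq}

Choose $m$ with $1\le m\le\min(n,r)$, and let $C=C_{n-m}$, $\OO$, $\mc G$ and $\phi$ be as in Lemma \ref{lm:formal}.
Put $\OO_j=\OO/\pi^j$ and $U_j=(\Aff^j\setminus0)^r$.
The torus $\Gm^r$ acts freely on $U_j$ by scaling, and $\Gm^r=U_1\subset U_2\subset\cdots$.
For a subgroup $H\subset\mu_N^r$ and a smooth $H$-variety $Y$ put
$$\OO^*_H(Y)=\varprojlim_j\ \OO_j^*\bigl((Y\times U_j)/H\bigr).$$
The transition maps are surjective.
Indeed, $U_j$ is the zero section of a vector bundle that is open in $U_{j+1}$,
so this follows from localization and homotopy invariance.

Smooth projective $\mu_N^r$-varieties form a tensor category with morphisms $\OO^*_{\mu_N^r}(Y\times Y')$.
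Raising all coordinates of $U_j$ to the power $M$ gives a functor from the category for $N$ to the category for $NM$.
Let $\Eq$ be the idempotent completion of the colimit of these categories.
Restriction to the generic point of $U_1/\mu_N^r$ and reduction modulo $\mathfrak m$ give a tensor functor
$$\rho\colon\Eq\to\Tw,\qquad Y\mapsto M(Y^\xi).$$

\begin{Prop}\label{prop:lift}
The functor $\rho$ is bijective on isomorphism classes. In particular, it induces a ring isomorphism $\KK(\Eq)\cong\KK(\Tw)$.
\end{Prop}
\begin{proof}
The functor is full, by localization and the surjectivity of the transition maps.
Fix $N$ and $Y$, and put $B_j=U_j/\mu_N^r$.
Let $A_j=\OO_j^*((Y\times Y\times U_j)/\mu_N^r)$ be the ring of relative correspondences over $B_j$.
We claim that every element $g$ of the kernel of
$$A_j\to\Kn^*(Y^\xi\times Y^\xi)$$
is nilpotent.

The reduction $\bar g$ of $g$ modulo $\mathfrak m$ vanishes over a dense open subset of $B_1$.
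An open subset of $B_j$ is a vector bundle over $B_1$, and the family over it is pulled back from $B_1$.
By homotopy invariance, $\bar g$ vanishes over a dense open subset of $B_j$.
By Lemma \ref{lm:nilp}, a power of $g$ lies in $\mathfrak mA_j$.
Every finitely generated ideal contained in $\mathfrak m\OO_j$ is nilpotent, which proves the claim.

Idempotents lift along surjections with nil kernel.
So an idempotent of $M(Y^\xi)$ lifts successively to all $A_j$, and $\rho$ is essentially surjective.

Suppose that $(Y,e)$ and $(Y',e')$ have isomorphic images.
Lift mutually inverse isomorphisms to $f=e'fe$ and $f'=ef'e'$.
Then $f'f-e$ is nilpotent in every $A_j$.
So $f'f$ is invertible in every $eA_je$, and hence in the limit.
The same holds for $ff'$, and $f$ is an isomorphism.
\end{proof}

\begin{Lm}\label{lm:central}
The graphs of an element $\gamma\in G$ define a tensor automorphism of the identity functor of $\Eq$.
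\end{Lm}
\begin{proof}
The graphs are $G$-stable because $G$ is commutative.
We must show that $\gamma\times\gamma$ acts trivially on $\OO_j^*((Y\times Y'\times U_j)/\mu_N^r)$.
It acts on the quotient variety as $\gamma^{-1}$ acts on $U_j$, that is, as a $k$-point of $\Gm^r$.
For any smooth $Z$ the pull-back $\OO_j^*(Z)\to\OO_j^*(\Gm^r\times Z)$ is surjective,
so all $k$-points of $\Gm^r$ act in the same way.
\end{proof}

\section{Fixed loci and characters}\label{sec:fix}

We keep the notation of Section \ref{sec:eq}.
Let $P=\ZZ_p(1)^m\subset G$ be the product of the first $m$ factors of $\Pi$.
We regard $\phi$ as an injective homomorphism from the character group of $P$ to $\mc G(\mathfrak m)$.
When $N$ is fixed, we also write $P$ for the image $\mu_{p^e}^m$ of this group in $\mu_N^r$.

\subsection{Evaluation at torsion points}

Let $Z$ be a smooth projective variety with the trivial action of $P$.
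The quotient $(\Aff^j\setminus0)/\mu_{p^e}$ is the complement of the zero section in a line bundle of degree $-p^e$ on $\PP^{j-1}$.
Therefore
$$\OO_j^*(Z\times U_j/P)=\OO_j^*(Z)[x_1,\ldots,x_m]/\bigl(x_i^j,\ [p^e](x_i)\bigr),$$
where $x_i=c_1(\chi_i)$ and the $\chi_i$ are the coordinate characters.
For $j'$ large compared with $j$, the substitution $x_i\mapsto\phi(\chi_i)$ defines a ring homomorphism
\begin{equation}\label{eq:ev}
\OO_{j'}^*(Z\times U_{j'}/P)\to\OO^*_\num(Z)/\pi^j.
\end{equation}
By Lemma \ref{lm:finite}, $\OO^*_\num(Z)$ is $\pi$-adically complete. In the limit we get a ring homomorphism
$$\ev\colon\OO^*_P(Z)\to\OO_\num^*(Z)\subset C^*_\num(Z).$$
It sends $c_1(\chi)$ to $\phi(\chi)$.
It commutes with pull-backs and push-forwards in $Z$, and with the change of $N$.

Now let $Y$ be any smooth projective $P$-variety.
Let $\iota\colon Y^P\to Y$ be the inclusion of the fixed locus and $\mc N$ its normal bundle.
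Put $\epsilon_Y=\ev(c_{top}(\mc N))$.
The characters occurring in $\mc N$ are non-trivial and $\phi$ is injective.
So on each component of $Y^P$ the class $\epsilon_Y$ is the sum of a non-zero constant and a nilpotent element.
Thus $\epsilon_Y$ is invertible in $C^*_\num(Y^P)$.

The usual localization formula holds in this setting.

\begin{Lm}\label{lm:loc}
Let $q\colon Y\times Z\to Z$ and $q^P\colon Y^P\times Z\to Z$ be the projections, where $P$ acts trivially on $Z$.
For $z\in\OO^*_P(Y\times Z)$ we have
$$\ev(q_*z)=q^P_*\bigl(\epsilon_Y^{-1}\ev(\iota^*z)\bigr).$$
\end{Lm}
\begin{proof}
On a stable affine open subset of $Y$, the ideal of $Y^P$ is generated by semi-invariants of non-trivial weight.
So $Y\setminus Y^P$ is covered by finitely many stable open sets $V_l$
such that the line bundle of some character $\chi^{(l)}\ne1$ is equivariantly trivial on $V_l$.
Put $x=\prod_lc_1(\chi^{(l)})$.
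Applying the localization sequence once for each $l$,
we see that $x$ vanishes on $((Y\setminus Y^P)\times U_j)/P$ for every $j$.
Hence at level $j$ we have $x\cdot1_Y=\iota_*w_j$ for some $w_j$.
The self-intersection formula and the projection formula give
$$x=c_{top}(\mc N)\,w_j,\qquad x\cdot q_*z=q^P_*(w_j\cdot\iota^*z).$$

The constant $c=\ev(x)$ is non-zero.
Choose a non-zero $c'\in\OO$ such that $\nu=c'\epsilon_Y^{-1}$ lies in $\OO^*_\num(Y^P)$.
Apply \eqref{eq:ev} to the two equalities at level $j'$.
The first shows that $c'w_{j'}$ is sent to $c\nu$.
The second then gives
$$cc'\ev(q_*z)\equiv c\,q^P_*\bigl(\nu\ev(\iota^*z)\bigr)\mod\pi^j.$$
This holds for all $j$, with $c$ and $c'$ independent of $j$. The lemma follows.
\end{proof}

\subsection{The fixed point functor}

\begin{Prop}\label{prop:Phi}
There is an additive tensor functor $\Phi\colon\Eq\to\Num_{n-m}(k)$ with $\Phi(Y)=M(Y^P)$.
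It sends the graph of $\gamma\in G$ on $Y$ to the graph of $\gamma$ on $Y^P$.
\end{Prop}
\begin{proof}
For a morphism $f$ from $Y_1$ to $Y_2$ put
$$\Phi(f)=\epsilon_{Y_1}^{-1}\ev\bigl(f|_{Y_1^P\times Y_2^P}\bigr).$$
Let $g$ be a morphism from $Y_2$ to $Y_3$.
The restriction of $g\circ f$ to $Z=Y_1^P\times Y_3^P$ is the push-forward along $Y_2\times Z\to Z$
of the product of the pull-backs of $f$ and $g$.
Lemma \ref{lm:loc} for this projection gives $\Phi(g\circ f)=\Phi(g)\circ\Phi(f)$.

The graph of $\gamma$ meets $Y^P\times Y^P$ in the graph of $\gamma|_{Y^P}$, with excess bundle $\mc N$.
The excess intersection formula gives the last assertion.
For $\gamma=1$ it shows that $\Phi$ preserves identities.
The functor preserves tensor products because $\epsilon_{Y\times Y'}=\epsilon_Y\times\epsilon_{Y'}$.
\end{proof}

\begin{Cr}\label{cr:chars}
\begin{enumerate}[i)]
\item If $r\le n$, there is a ring homomorphism $\partial_0\colon\KK(\Tw)\to\KK(\Num_{n-r}(k))$
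such that $\partial_0[M(Y^\xi)]=[M(Y^\Pi)]$.
\item If $r=n+1$ and $k$ is algebraically closed,
there is a ring homomorphism $\theta_0\colon\KK(\Tw)\to\ZZ[\mu_{p^\infty}]$
such that $\theta_0[M(Y^\xi)]=\chi(Y^\Pi)$.
\end{enumerate}
\end{Cr}
\begin{proof}
By Proposition \ref{prop:lift}, it is enough to define the maps on $\KK(\Eq)$.

i) Take $m=r$, so that $P=\Pi$, and use $\Phi$.

ii) Take $m=n$, so that $C=\CC_p$.
Let $\gamma$ be a topological generator of the last factor of $\Pi$, and put
$$\theta_0[M]=\tr\bigl(\gamma\mid\Phi(M)\bigr)\in\CC_p .$$
By Lemma \ref{lm:central} this is a well-defined ring homomorphism.
For $M=Y$ it is the intersection number of the graph of $\gamma$ with the diagonal of $Y^P$.
As $\gamma$ has finite order on $Y$, this number is the Euler characteristic of the fixed locus $Y^\Pi$.

To see that the values lie in $\ZZ[\mu_{p^\infty}]$, decompose $\Phi(M)$ according to the eigenvalues of $\gamma$.
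It remains to check that an idempotent in $\Num_0(k)$ has integral trace.
It lifts to the finite-dimensional algebra of correspondences modulo homological equivalence for $p$-adic \'etale cohomology.
There its trace is the difference of the dimensions of the even and the odd parts of its image.
\end{proof}

\section{Specialization to generic twists}\label{sec:spec}

If $z=\sum a_i[Y_i]$ is a formal integral combination of smooth projective $G$-varieties over $k$, we write
$$[M(z^\xi)]=\sum a_i[M(Y_i^\xi)]\in\KK(\Tw),\qquad[z^\Pi]=\sum a_i[Y_i^\Pi]\in\V(k).$$
This section is devoted to the following result, which holds for all $r$ and $n$.

\begin{Th}\label{th:sp}
There is a ring homomorphism $\spe\colon\KK(\Mot_n(K_r))\to\KK(\Tw)$ with the following property.
For every smooth projective variety $X$ over $K_r$ there is a combination $z$ as above such that
$$\spe[M(X)]=[M(z^\xi)]\qquad\text{and}\qquad S_p^r(X)=[z^\Pi].$$
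\end{Th}

\subsection{Equivariant semistable models}

\begin{Lm}\label{lm:ssr}
Let a finite group $H$ act on a smooth projective variety $Y$ over $F((t))$, and let $N_0\ge1$.
There are a multiple $N$ of $N_0$ and a regular projective model $\mc Y$ of $Y\ot F((\tau))$, where $\tau^N=t$, such that
\begin{enumerate}[i)]
\item the action of $H\times\mu_N$ extends to $\mc Y$;
\item the special fibre is a reduced strict normal crossings divisor $\sum D_i$,
where the $D_i$ are smooth, possibly disconnected, and stable under $H\times\mu_N$.
\end{enumerate}
\end{Lm}
\begin{proof}
We check that the construction of \cite[Ch.~II--III]{KKMS} can be made equivariant.
By functorial resolution \cite{Te}, $Y$ has an $H$-equivariant regular projective model with strict normal crossings.
After blowing up the strata, we may assume that distinct components in one $H$-orbit are disjoint.
So the special fibre is $\sum_{l\in\Lambda}m_lE_l$ with each $E_l$ smooth and $H$-stable.

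Consider the simplex $\Delta=\{x\in\mathbb R_{\ge0}^\Lambda:\sum m_lx_l=1\}$.
By the combinatorial theorem of \cite[Ch.~III]{KKMS},
there is a common multiple $N$ of $N_0$ and the $m_l$ for which
$\Delta$ has a projective triangulation that is unimodular with respect to $\frac1N\ZZ^\Lambda$.
The normalized base change of the model to $F[[\tau]]$ is toroidal and carries an action of $H\times\mu_N$.
Its polyhedral complex has an invariant map to $\Delta$,
which identifies every cell with a face of $\Delta$ equipped with this lattice.

Pull back the triangulation, and let $\mc Y$ be the corresponding projective toroidal modification.
It is equivariant and semistable.
Let $D_i$ be the union of the components lying over the $i$-th vertex of the triangulation.
These components are disjoint, because the map to $\Delta$ is injective on every cell.
\end{proof}

\subsection{Iterated nearby cycles}

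For $0\le j\le r$ put $L_j=L((u_1))\ldots((u_j))$.
We embed $K_j$ into $L_j$ by substituting
$$t_i=s_iu_i\qquad(1\le i\le j)$$
in Laurent series. Here $K_0=k$ and $L_0=L$.
Composing the functors of Theorem \ref{th:ayoub}, we get $\Psi^j\colon\SH(L_j)\to\SH(L)$.

Let $\mc T$ and $\mc H$ be the categories of Section \ref{sec:weights}
for the family of generic twists of smooth projective $G$-varieties.
Extension of coefficients gives a tensor functor $\mc H\to\Tw$.
Composing it with the weight complex functor, we obtain a triangulated tensor functor
$$W\colon\mc T\to K^b(\Tw).$$

\begin{Def}
An object $A\in\SH(L_j)$ is \emph{admissible} if $\Psi^j(A)\wedge\MGL$ belongs to $\mc T$.
Its \emph{class} $\cl(A)\in\KK(\Tw)$ is then the Euler characteristic of $W(\Psi^j(A)\wedge\MGL)$.
\end{Def}

Admissible objects form a triangulated subcategory, on which $\cl$ is additive.
By \eqref{eq:kleisli}, admissibility and the class depend only on the module $A\wedge\MGL$.
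They are not affected by a twist $(i)[2i]$.
The Thom isomorphism for $\MGL$ therefore gives the following.
If $a\colon Z\to\Spec L_j$ is a variety with $h(Z)$ admissible and $E$ is a vector bundle on $Z$, then
\begin{equation}\label{eq:thom}
a_!\Sigma^{-E}\un\ \text{ is admissible, and }\ \cl(a_!\Sigma^{-E}\un)=\cl(h(Z)).
\end{equation}

Let $G_j\subset G$ be the product of the factors $\hat\mu$ with indices $j+1,\ldots,r$,
and let $\Pi_j=\Pi\cap G_j$.
For a $G_j$-variety $Z$ over $K_j$ we denote by $Z^\xi$ the twist of $Z\ot_{K_j}L_j$
by the torsor of roots of $s_{j+1},\ldots,s_r$.
For $j=0$ this is the generic twist, and for $j=r$ it is just the base change.

\begin{Prop}\label{prop:class}
Let $Z$ be a $G_j$-variety over $K_j$. Then $h(Z^\xi)$ is admissible,
and there is a combination $z$ of smooth projective $G$-varieties over $k$ such that
$$\cl(h(Z^\xi))=[M(z^\xi)]\qquad\text{and}\qquad S_p^j(Z^{\Pi_j})=[z^\Pi].$$
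\end{Prop}
\begin{proof}
We use induction on $j$.
If the assertion holds for two of the varieties $Z$, $Z'$, $Z\setminus Z'$, where $Z'$ is closed and stable,
then it holds for the third.
By equivariant resolution of singularities and induction on the dimension,
it is enough to treat a smooth projective variety $Z=Y$.

{\bf Base of induction ($j=0$).} Take $z=[Y]$.

{\bf Induction step ($j-1\to j$).}
Put $F=K_{j-1}$ and $t=t_j$.
Choose $N$ and $\mc Y$ as in Lemma \ref{lm:ssr}, and write $N=p^ed$ with $d$ prime to $p$.
We take $N$ so divisible that $G_j$ acts through $\mu_N^{r-j}$ and
$S_p(Y^{\Pi_j})=S(Y^{\Pi_j}\ot F((t^{1/d})))$.
The special fibre $D=\sum D_i$ is a $G_{j-1}$-variety over $F$, the $j$-th factor acting through $\mu_N$.
Let $D^\circ$ be its smooth locus.
We will show that $h(Y^\xi)$ is admissible and that
\begin{equation}\label{eq:step}
S_p(Y^{\Pi_j})=[(D^\circ)^{\Pi_{j-1}}],\qquad \cl(h(Y^\xi))=\cl\bigl(h((D^\circ)^\xi)\bigr).
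\end{equation}
The combination $z$ that the induction hypothesis provides for $D^\circ$ then works for $Y$.

1. \emph{The Serre invariant.}
Let $\mc U$ be the smooth locus of $\mc Y$ over $F[[\tau]]$.
It is a weak N\'eron model with special fibre $D^\circ$.
The fixed locus $\mc U^{\Pi_j}$ is smooth over $F[[\tau]]$ and closed in $\mc U$.
So it is a weak N\'eron model of $Y^{\Pi_j}\ot F((\tau))$.
Lemma \ref{lm:edixhoven}, applied to the extension $F((\tau))/F((t^{1/d}))$ with group $\mu_{p^e}$,
gives the first equality in \eqref{eq:step}.

2. \emph{A model of the twist.}
Let $w^N=u_j$ and $L'=L_{j-1}(s_j^{1/N},\ldots,s_r^{1/N})$.
This is a Galois extension of $L_{j-1}$ with group $\Gamma=\mu_N^{r-j+1}$.
The homomorphism
$$F[[\tau]]\to L'[[w]],\qquad \tau\mapsto s_j^{1/N}w,$$
extends the substitution $t=s_ju_j$.
It is $\Gamma$-equivariant if $\Gamma$ acts trivially on $w$.
It has ramification index one, so $\mc Y\ot L'[[w]]$ is again regular and semistable.
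Its quotient by the diagonal action of $\Gamma$ is, by \'etale descent,
a regular projective semistable scheme over $L_{j-1}[[w]]$.
The generic fibre of this quotient is $Y^\xi\ot L_{j-1}((w))$,
and the special fibre is $D^\xi=\sum D_i^\xi$.

3. \emph{The nearby cycles.}
By Theorem \ref{th:ayoub}~ii) and iii), we have $\Psi(h(Y^\xi))\cong a_!A$,
where $A\in\SH(D^\xi)$ restricts to $v_{i*}\un$ on each $D_i^\xi$.
For a non-empty set of indices $I$, let $D_I^\circ$ be the set of points that lie on $D_i$ exactly for $i\in I$.
It is a $G_{j-1}$-variety.
By localization, $a_!A$ is an iterated extension of the objects
$$A_I=(a_I)_!\bigl(A|_{(D_I^\circ)^\xi}\bigr),$$
where $a_I$ is the structure morphism of $(D_I^\circ)^\xi$.

Choose $i\in I$ and restrict \eqref{eq:purity} from $D_i^\xi$ to $(D_I^\circ)^\xi$.
We find that $A_I$ is an iterated extension of the objects $(a_I)_!\Sigma^{-N_J}\un[\,|J|\,]$
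for $J\subset I\setminus\{i\}$.
These are admissible by \eqref{eq:thom} and the induction hypothesis, and
$$\cl(A_I)=\sum_{J\subset I\setminus\{i\}}(-1)^{|J|}\cl\bigl(h((D_I^\circ)^\xi)\bigr).$$
The sum vanishes unless $|I|=1$, and the strata with $|I|=1$ make up $D^\circ$.
Thus $h(Y^\xi)$ is admissible, and the second equality in \eqref{eq:step} holds.
\end{proof}

\subsection{Proof of Theorem \ref{th:sp}}

Let $X$ be smooth projective over $K_r$.
By Proposition \ref{prop:class} for $j=r$, we can form the complex
$$\mc S(X)=W\bigl(\Psi^r(h(X\ot L_r))\wedge\MGL\bigr)\in K^b(\Tw).$$
The base change, the functors \eqref{eq:kleisli} and $W$ are additive tensor functors.
So $\mc S$ is an additive tensor functor on graded cobordism correspondences over $K_r$.
It sends the Tate objects to the unit, and it sends an element of $\LL$ to its image in $\overline\FF_p$.
Hence the maps $\Omega^*(X\times X')\to\Hom(\mc S(X),\mc S(X'))$ are $\LL$-linear
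and extend to $\Kn^*(X\times X')$.

As $K^b(\Tw)$ is idempotent complete, we obtain an additive tensor functor
$$\mc S\colon\Mot_n(K_r)\to K^b(\Tw).$$
Define $\spe[M]$ to be the Euler characteristic of $\mc S(M)$.
Then $\spe[M(X)]=\cl(h(X\ot L_r))$, and Proposition \ref{prop:class} provides the combination $z$. \qed

\section{The main theorems and their consequences}\label{sec:main}

For $p=2$ we use the following facts \cite{SS,LS}.
The map $\alpha\mapsto L_\alpha$ is a homomorphism from $\mathrm{K}^M_{n+1}(F)/2$
to the group of invertible objects of $\Mot_n(F)$.
If $\alpha$ is a symbol, Rost's decomposition of the Pfister quadric gives
\begin{equation}\label{eq:pfister}
[M(Q_\alpha)]=2^n(1+[L_\alpha])\quad\text{in }\KK(\Mot_n(F)).
\end{equation}
At every height less than $n$, the motive of $Q_\alpha$ is a sum of $2^{n+1}$ Tate motives.
Formula \eqref{eq:pfister} also holds at height $0$,
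if $L_\alpha$ denotes the Artin motive of the quadratic character $\alpha$.

\subsection{The residue}

\begin{Th}\label{th:residue}
For $1\le r\le n$ there is a ring homomorphism $\partial\colon\KK(\Mot_n(K_r))\to\KK(\Num_{n-r}(k))$ such that:
\begin{enumerate}[i)]
\item for every smooth projective $X$, the element $\partial[M(X)]$ is the image of $S_p^r(X)$
under $\V(k)\to\KK(\Num_{n-r}(k))$;
\item if $p=2$ and $r=1$, then $\partial[L_\alpha]=[L_{\partial\alpha}]$ for every $\alpha\in\mathrm{K}^M_{n+1}(k((t)))/2$.
\end{enumerate}
\end{Th}
\begin{proof}
Put $\partial=\partial_0\circ\spe$.
With $z$ as in Theorem \ref{th:sp}, Corollary \ref{cr:chars} shows that
$\partial[M(X)]$ is the image of $[z^\Pi]=S_p^r(X)$. This proves i).

Both sides of ii) are multiplicative in $\alpha$.
The group $\mathrm{K}^M_{n+1}(k((t)))/2$ is generated by symbols defined over $k$
and by products $\{t\}\beta$ with $\beta$ a symbol over $k$.
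If $\alpha$ is a symbol over $k$, then i) and \eqref{eq:pfister} give
$$2^n(1+\partial[L_\alpha])=[M(Q_\alpha)]=2^{n+1}\quad\text{in }\KK(\Num_{n-1}(k)).$$
If $\alpha=\{t\}\beta$, then Example \ref{ex:twist} gives
$$2^n(1+\partial[L_\alpha])=2[M(Q_\beta)]=2^n(1+[L_\beta]).$$
The target is torsion-free, so $\partial[L_\alpha]$ equals $1$ in the first case and $[L_\beta]$ in the second.
\end{proof}

\begin{Rk}
For $n=r=1$ the source category has characteristic $p$ and the target has characteristic $0$.
So $\partial$ is not induced by an additive functor.
Functoriality is lost in Proposition \ref{prop:lift}, where objects lift uniquely but morphisms do not.
\end{Rk}

\subsection{The trace formula}

In this subsection $k$ is algebraically closed.

\begin{Th}\label{th:trace}
There is a ring homomorphism $\theta\colon\KK(\Mot_n(K_{n+1}))\to\ZZ[\mu_{p^\infty}]$ such that
$$N_p(X)=\theta[M(X)]$$
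for every smooth projective variety $X$ over $K_{n+1}$.
If $p=2$, then $\theta[L_{\{t_1,\ldots,t_{n+1}\}}]=-1$.
\end{Th}
\begin{proof}
Put $\theta=\theta_0\circ\spe$. With $z$ as in Theorem \ref{th:sp},
$$\theta[M(X)]=\theta_0[M(z^\xi)]=\chi(z^\Pi)=\chi(S_p^{n+1}(X))=N_p(X).$$
By Example \ref{ex:twist}, $N_2(Q_{\{t_1,\ldots,t_{n+1}\}})=0$.
The last assertion now follows from \eqref{eq:pfister}.
\end{proof}

\begin{Cr}\label{cr:chow}
Let $X$ and $X'$ be smooth projective varieties over $K_r$.
Then $N_p(X)=N_p(X')$ in each of the following cases:
\begin{enumerate}[i)]
\item their $\Kn$-motives are isomorphic for some $n\ge\max(1,r-1)$;
\item their Chow motives with $\FF_p$-coefficients are isomorphic;
\item $r\le2$ and their bounded derived categories of coherent sheaves are $K_r$-linearly equivalent.
\end{enumerate}
\end{Cr}
\begin{proof}
i) Extend scalars to $K_{n+1}$.
This does not change $N_p$, because $S_p$ sends a constant variety to itself.
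Now apply Theorem \ref{th:trace}.

ii) We use the argument of Vishik and Yagita \cite{VY}.
The map from $\Omega^*\ot_\LL\FF_p[v_n]$ to $\CH^*/p$ is surjective, with kernel generated by $v_n$.
On correspondences of degree zero this kernel is nilpotent for reasons of dimension.
So the isomorphism lifts, and setting $v_n=1$ we are in case i) for every $n$.

iii) By Orlov's theorem \cite{Or}, the equivalence and its inverse are given by kernels on $X\times X'$.
Their classes are mutually inverse correspondences in K-theory.
K-theory modulo $p$ is a free theory of height one \cite{LM}, so we are in case i) with $n=1$.
\end{proof}

In the same way, Theorem \ref{th:residue} shows that the class of $S_p(X)$ in $\KK(\Num_0(k))$
is a derived invariant of a variety $X$ over $k((t))$.

\begin{Exl}
For $p=2$ the number of variables in Theorem \ref{th:trace} cannot be increased.
Over $K_{n+2}$, the quadric $Q_{\{t_1,\ldots,t_{n+2}\}}$ has the same $\Kn$-motive as the split quadric.
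The values of $N_2$ are $0$ and $2^{n+2}$.
\end{Exl}

\begin{Exl}
One cannot count points over $K_r$ itself instead of its prime-to-$p$ extension.
Let $\ell\ne p$ be a prime, let $E=K_2(t_1^{1/\ell},t_2^{1/\ell})$,
and let $E_0,\ldots,E_\ell$ be its subfields of degree $\ell$ over $K_2$.
The spectra of $E\times(K_2)^{\times\ell}$ and of $E_0\times\cdots\times E_\ell$
have isomorphic permutation representations over $\FF_p$,
and hence isomorphic $\Kn$-motives for all $n$.
The first has $\ell$ rational points and the second has none.
\end{Exl}

\subsection{Application: moduli of geometrically split motives}

Let $k=\CC$ and $p=2$.
Let $f\in\CC[z]$ be a squarefree polynomial of degree at least $3$,
and let $J_f$ be the Jacobian of the smooth projective curve $\Gamma_f$ with equation $y^2=f(z)$.
Choose a smooth projective rational surface $Y_f$
on which the birational involution $(z,y)\mapsto(z,f(z)/y)$ is regular.
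Let $X_f$ be its twist by $\CC((\sqrt t))/\CC((t))$.
This is a smooth projective model of the conic bundle $a^2-tb^2=f(z)$.
Over $\CC((\sqrt t))$ its motive is a sum of Tate motives.

\begin{Cr}\label{cr:moduli}
If $X_f$ and $X_g$ have isomorphic $\mathrm{K}(1)$-motives, or isomorphic Chow motives modulo $2$,
then $J_f$ and $J_g$ are isogenous.
In particular, some sum of Tate motives has uncountably many non-isomorphic forms over $\CC((t))$,
all of which are split by $\CC((\sqrt t))$.
\end{Cr}
\begin{proof}
As in Corollary \ref{cr:chow}, it is enough to treat $\mathrm{K}(1)$-motives.
The fixed locus of the involution on $Y_f$ consists of $\Gamma_f$, rational curves and points,
since birational maps of smooth surfaces do not contract curves of positive genus.
By Theorem \ref{th:residue} and Example \ref{ex:twist},
$$\partial[M(X_f)]\in[h^1(\Gamma_f)]+\ZZ\cdot[\un]\subset\KK(\Num_0(\CC)).$$
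In $\Num_0(\CC)$ we have $\Hom(\un,h^1(\Gamma_f))=0$ and
$\Hom(h^1(\Gamma_f),h^1(\Gamma_g))=\Hom(J_f,J_g)\ot\CC_p$.
By the Krull--Schmidt theorem, $h^1(\Gamma_f)\cong h^1(\Gamma_g)$.
So $\Hom(J_f,J_g)\ot\CC_p$ contains an invertible element.
Invertibility is a Zariski open condition, so $\Hom(J_f,J_g)\ot\QQ$ contains one as well.

For the last assertion, note that the $J_f$ fall into uncountably many isogeny classes,
while there are only countably many sums of Tate motives.
\end{proof}

The Galois cohomology groups of $\CC((t))$ with finite coefficients are finite.
So Galois cohomology cannot classify geometrically split Morava motives in general.
This does not contradict the conjecture of \cite{LS} on cohomological invariants,
which assumes in addition that the rational motive is split over the base field.

\end{document}
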